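\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title{Exponential mixing for Anosov flows with rough invariant foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

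\begin{abstract}
We consider smooth transitive Anosov flows, in any dimension, whose stable and
unstable bundles have dominated splittings into bunched blocks. We show that if
such a flow is not jointly integrable, then it is exponentially mixing for every
H\"older equilibrium state. No smoothness of the invariant foliations is assumed.
As a consequence, the Bowen--Ruelle conjecture holds for all smooth flows that are
$C^1$ close to the suspension of a hyperbolic toral automorphism or to a locally
symmetric geodesic flow of negative curvature, and for all their time changes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Let $\varphi_t$ be a $C^\infty$ transitive Anosov flow on a closed manifold $M$.
Every H\"older function on $M$ has a unique equilibrium state $\nu$. The SRB measure
and the measure of maximal entropy are of this kind. If the flow is topologically
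mixing, then $\nu$ is mixing \cite{BR}: for $U,V\in L^2(\nu)$,
\begin{equation}\label{mix}
\int U\cdot V\circ\varphi_t\dd\nu-\int U\dd\nu\int V\dd\nu\to0 .
\end{equation}
The Bowen--Ruelle conjecture asserts that the convergence is exponential when $U$
and $V$ are H\"older. Dolgopyat \cite{Do} gave it a geometric form: exponential
mixing should hold as soon as the strong stable and strong unstable foliations are
not jointly integrable.

When the strong stable foliation is smooth, one can collapse its leaves and obtain a
suspension of an expanding map under a $C^1$ roof function. Avila, Gou\"ezel and
Yoccoz \cite[Theorem 2.7]{AGY}, extending \cite{Do} and \cite{BV}, proved exponential
mixing for such suspensions, for suitable doubling measures, when the roof function
is not cohomologous to a locally constant one. This is the abstract result behind
their theorem on the Teichm\"uller flow. For a general Anosov flow, however, the roof
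function obtained in this way is only H\"older. Our aim is to dispense with the
smoothness of the foliations and with the doubling property.

We call a flow \emph{blockwise bunched} if $E^u$ and $E^s$ have dominated splittings
such that, inside each block, the defect of conformality is weaker than the
hyperbolicity of the flow. The rates of two different blocks may be as far apart as
one likes. The condition is $C^1$ open, is preserved by time changes, and holds
automatically if the blocks are one-dimensional.

\begin{mainthm}
A blockwise bunched transitive Anosov flow of class $C^\infty$ which is not jointly
integrable mixes exponentially, for every H\"older equilibrium state and all H\"older
observables.
\end{mainthm}

The definitions are in \S\ref{anosov}, and the precise statement is
Theorem~\ref{main}.

Without further hypotheses, failure of joint integrability was known to give
superpolynomial mixing \cite{Do}. Exponential mixing was proved for contact flows by
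Liverani \cite{Li} (volume) and Stoyanov \cite{St} (Gibbs measures), and for the SRB
measure of flows with a $C^1$ stable bundle by Butterley and War \cite{BW}. The closest
earlier result is that of Tsujii and Zhang \cite{TZ}, who, following work of Chernov
\cite{Ch} and Tsujii \cite{Ts}, proved the conjecture in dimension three. In higher
dimension, to our knowledge, all previous results require a contact structure or a
$C^1$ strong foliation.

The proof falls into two parts. In the first, we study the temporal distance, which
measures the failure of joint integrability. We show that at small scales it is
approximated, with an arbitrarily good exponential rate, by functions belonging to a
finite-dimensional space attached to each unstable leaf. These spaces are invariant
under the flow and vary continuously with the leaf. This forces a unique continuation
property, although their elements are merely continuous. It follows that the temporal
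distance shrinks in a controlled way along \emph{every} sequence of cylinders. In the
second part, we show that this control alone yields a Dolgopyat estimate. The size of
the temporal distance is used there as the metric.

\begin{cor}\label{algebraic}
Let $Z_0$ generate the suspension of a hyperbolic automorphism of a torus, or the
geodesic flow of a closed locally symmetric manifold of negative curvature. Let $Z$
be a $C^\infty$ vector field sufficiently $C^1$ close to $Z_0$, and let $\varphi_t$ be
any $C^\infty$ time change of its flow. If $\varphi_t$ is topologically mixing, then it
is exponentially mixing for every H\"older equilibrium state.
\end{cor}

In particular, a suspension of a hyperbolic toral automorphism under a smooth roof
function is exponentially mixing unless the roof function is cohomologous to a
constant. Three-dimensional flows are blockwise bunched, so we also obtain a short
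proof of the theorem of \cite{TZ}.

\begin{rem}
The idea of approximating the temporal distance by means of the jets of the invariant
foliations (``templates''), read in normal coordinates, is due to Tsujii and Zhang.
Our normal form is obtained by the method of Guysinsky and Katok \cite{GK}; see also
\cite{KS}, and \cite{A+} for triangular normal forms. The new points are the
continuous systems of functions on whole leaves (Lemmas~\ref{remez}
and~\ref{saturate}) and the criterion of Theorem~\ref{abstract}.

We do not prove the Bowen--Ruelle conjecture for all Anosov flows. Blockwise bunching
is used in exactly one place, Lemma~\ref{normal}, and normal forms of that kind need
not exist for arbitrary sequences of contractions \cite{A+}.
\end{rem}

\section{Statements of the results}

Throughout, $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Exponential mixing for regular roof functions}\label{symbolic}

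Let $(\Sigma,\sigma)$ be a topologically mixing two-sided subshift of finite type. We
write its points as $\zeta=(p,x)$, where $p=(\zeta_n)_{n<0}$ is the \emph{past} and
$x=(\zeta_n)_{n\ge0}\in\Sigma^+$ is the \emph{future}. All words and concatenations
are understood to be admissible. For a nonempty word $u$, we denote by $|u|$ its length
and by $[u]\subset\Sigma^+$ its cylinder.

Let $r:\Sigma\to(0,\infty)$ be H\"older, with Birkhoff sums $r_n$. Let $\psi_t$ be the
suspension flow on $\Sigma_r=(\Sigma\times\R)/((\zeta,s+r(\zeta))\sim(\sigma\zeta,s))$.
A function on $\Sigma_r$ is called H\"older if its lift is H\"older on
$\Sigma\times[-L,L]$ for each $L$. The Gibbs measure $\mu$ of a H\"older potential on
$\Sigma$ gives an invariant probability measure $\mu_r$, proportional to
$\mu\otimes\Leb$.

If $x,x'$ have the same first letter and $p,p'$ are pasts which can precede it, their
\emph{temporal distance} is
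\[
\Delta(p,p';x,x')=\sum_{n\in\Z}\bigl[r(\sigma^n(p,x))-r(\sigma^n(p,x'))
-r(\sigma^n(p',x))+r(\sigma^n(p',x'))\bigr].
\]
The series converges absolutely, and $\Delta$ is additive in each pair of variables:
for instance $\Delta(p,p';x,x')+\Delta(p',p'';x,x')=\Delta(p,p'';x,x')$. Set
\[
\omega(u)=\sup\{|\Delta(p,p';x,x')|\;:\;x,x'\in[u],\ p,p'\text{ arbitrary}\}.
\]
We have $\omega(u)\le Ce^{-c|u|}$. Since $\Delta(pv,p'v;x,x')=\Delta(p,p';vx,vx')$,
both $\omega(uv)$ and $\omega(vu)$ are at most $\omega(u)$.

\begin{definition}\label{regular}
The roof function $r$ is \emph{regular} if $\omega(u)>0$ for all $u$, and
\begin{enumerate}
\item there is $c>0$ such that $\omega(ui)\ge c\,\omega(u)$ for every word $u$ and
every letter $i$;
\item for each $\epsilon>0$ there is $m$ such that $\omega(uv)\le\epsilon\,\omega(u)$
and $\omega(vu)\le\epsilon\,\omega(u)$ for every $u$ and every $v$ with $|v|\ge m$.
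\end{enumerate}
\end{definition}

\begin{thm}\label{abstract}
If $r$ is regular and $\mu$ is a Gibbs measure, then the correlations of H\"older
functions under $\psi_t$, with respect to $\mu_r$, are bounded by $Ce^{-ct}$ times the
product of their H\"older norms. The constants depend only on $r$, $\mu$ and the
H\"older exponent.
\end{thm}

This is proved in Section~\ref{sec:abstract}, which is independent of
Sections~\ref{sec:model} to~\ref{sec:approx}.

\subsection{Anosov flows}\label{anosov}

Let $Z$ be the generator of $\varphi_t$, so that $TM=E^s\oplus\R Z\oplus E^u$. We fix
an adapted metric. The \emph{strong} leaves are denoted by $W^s(z)$ and $W^u(z)$, their
intrinsic distances by $d^s$ and $d^u$, and $B(z,\rho)$ is always a ball in $W^u(z)$.
For an invertible linear map, put $m(A)=\norm{A^{-1}}^{-1}$.

\begin{definition}\label{bunched}
The flow is \emph{blockwise bunched} if there are continuous invariant splittings
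$E^u=E^u_1\oplus\dots\oplus E^u_k$ and $E^s=E^s_1\oplus\dots\oplus E^s_l$ such that, at
every point and for all $t\ge0$,
\begin{enumerate}
\item $\norm{D\varphi_t|E^u_i}\le Ce^{-ct}m(D\varphi_t|E^u_{i+1})$ and
$\norm{D\varphi_t|E^s_{j+1}}\le Ce^{-ct}m(D\varphi_t|E^s_j)$;
\item for each block $E$ of either splitting,
\[
\frac{\norm{D\varphi_t|E}}{m(D\varphi_t|E)}\le Ce^{-ct}
\min\bigl\{m(D\varphi_t|E^u),\ \norm{D\varphi_t|E^s}^{-1}\bigr\}.
\]
\end{enumerate}
\end{definition}

The definition is symmetric under time reversal. It only involves the linear flow on
$TM/\R Z$, so it is invariant under time changes. By submultiplicativity, it amounts to
strict inequalities at a single large time; since dominated splittings persist, it is
$C^1$ open.

Fix a small $\delta>0$. If $d^s(z,z')\le\delta$ and $d^u(z,w)\le\delta$, there is a
unique small number $\Theta=\Theta_{z,z'}(w)$ such that the local stable leaf of $w$
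meets $\varphi_\Theta(W^u_{\mathrm{loc}}(z'))$. This number is continuous in $w$, and
is unchanged when $z,z',w$ are moved by the flow. We use this invariance to define it
for all triples which satisfy the two inequalities at some time. The flow is
\emph{jointly integrable} if $\Theta$ vanishes for all sufficiently small triples.

\begin{thm}\label{main}
Let $\varphi_t$ be a $C^\infty$ transitive Anosov flow which is blockwise bunched and
not jointly integrable. Let $\nu$ be the equilibrium state of a H\"older potential, and
let $0<\alpha\le1$. There exist $C,c>0$ such that, for all $U,V\in C^\alpha(M)$ and
$t\ge0$,
\[
\left|\int U\cdot V\circ\varphi_t\dd\nu-\int U\dd\nu\int V\dd\nu\right|
\le C\norm{U}_{C^\alpha}\norm{V}_{C^\alpha}e^{-ct}.
\]
\end{thm}

\begin{proof}[Proof of Corollary \ref{algebraic}]
The flow of $Z_0$ is blockwise bunched: take one block for each nonzero Lyapunov
exponent, so that the left side of (2) grows at most polynomially. Hence $\varphi_t$ is
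blockwise bunched. By structural stability it is orbit equivalent to the flow of $Z_0$,
and in particular transitive.

Suppose that it is jointly integrable. By Plante \cite{Pl}, the continuous $1$-form
which vanishes on $E^s\oplus E^u$ and equals $1$ on the generator is closed. The period
of a closed orbit is then the value of a fixed class in $H^1(M;\R)$ on that orbit. In
the toral case $H^1(M;\R)$ has dimension one, so all periods are multiples of one
number, and the flow is not topologically mixing. In the geodesic case there are two
closed orbits with opposite real homology classes (a geodesic and its reverse), and
their periods cannot both be positive. Thus Theorem~\ref{main} applies.
\end{proof}

In dimension three, a jointly integrable transitive flow is a suspension with constant
roof \cite{Pl}, so Theorem~\ref{main} applies to every topologically mixing Anosov flow.

\section{The symbolic model}\label{sec:model}

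We use the following standard coding \cite{Bo,Ra,BR}. There are $\Sigma$ and $r$ as in
\S\ref{symbolic}, and a H\"older map $\pi:\Sigma\to M$ with
$\varphi_{r(\zeta)}\pi(\zeta)=\pi(\sigma\zeta)$, such that:
\begin{itemize}
\item every H\"older equilibrium state is the image under
$(\zeta,s)\mapsto\varphi_s\pi(\zeta)$ of $\mu_r$, for some Gibbs measure $\mu$;
\item each $R_i=\pi\{\zeta_0=i\}$ lies in a smooth disc transverse to the flow, is the
closure of its interior in this disc, and has diameter much smaller than $\delta$;
\item the intersections of $R_i$ with local weak unstable leaves are the sets obtained
by fixing the past in $\pi(p,x)$, and its intersections with local weak stable leaves
are those obtained by fixing the future.
\end{itemize}
By Theorem~\ref{abstract}, Theorem~\ref{main} will follow once we know that $r$ is
regular.

For $\zeta,\zeta'$ with the same future, respectively the same past and the same letter
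at $0$, set
\begin{equation}\label{beta}
\beta^s(\zeta,\zeta')=\sum_{n\ge0}\bigl[r(\sigma^n\zeta')-r(\sigma^n\zeta)\bigr],\qquad
\beta^u(\zeta,\zeta')=\sum_{n<0}\bigl[r(\sigma^n\zeta)-r(\sigma^n\zeta')\bigr].
\end{equation}
Then $\varphi_{\beta^s(\zeta,\zeta')}\pi(\zeta')\in W^s(\pi\zeta)$ and
$\varphi_{\beta^u(\zeta,\zeta')}\pi(\zeta')\in W^u(\pi\zeta)$. Abbreviating $(p,x)$ to
$px$, we have
\begin{equation}\label{four}
\Delta(p,p';x,x')=\beta^u(px,px')+\beta^s(px',p'x')-\beta^s(px,p'x)-\beta^u(p'x,p'x').
\end{equation}
For $\zeta=(p,x)$, define $\kappa_\zeta:[x_0]\to W^u(\pi\zeta)$ by
$\kappa_\zeta(x')=\varphi_{\beta^u(px,px')}\pi(p,x')$. Formula \eqref{four} says that
\begin{equation}\label{dictionary}
\Delta(p,p';x,x')=\Theta_{z,z'}(\kappa_\zeta(x')),\qquad
z=\pi(p,x),\quad z'=\varphi_{\beta^s(px,p'x)}\pi(p',x).
\end{equation}

\begin{lem}\label{cylinders}
There are $\rho_0,\rho_1>0$ with the following property. For every $\zeta$ and every word
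$u$ beginning with $\zeta_0$, the set $\kappa_\zeta[u]$ lies in $B(\pi\zeta,\rho_1)$, has
diameter at most $Ce^{-c|u|}$, and contains a set $\varphi_{-s}B(w,\rho_0)$ with
$|s|\le C|u|$.
\end{lem}

\begin{proof}
For $|u|=1$ this holds with $s=0$, because $R_i$ has nonempty interior and its unstable
slices are related by uniformly continuous holonomies. For $|u|=n+1$, pick $\zeta'$ with
the same past as $\zeta$ and with future in $[u]$. Then
$\kappa_\zeta[u]=\varphi_{-s}\kappa_{\sigma^n\zeta'}[\zeta'_n]$, where
$s=r_n(\zeta')-\beta^u(\zeta,\zeta')$.
\end{proof}

\section{Reduction to an approximation estimate}

\subsection{Systems of functions on unstable leaves}

\begin{definition}\label{system}
A \emph{system} $\PP$ assigns to each $z\in M$ a finite-dimensional space $\PP_z$ of
continuous functions on the whole leaf $W^u(z)$, containing the constants, in such a way
that:
\begin{enumerate}
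\item $\PP_w=\PP_z$ for $w\in W^u(z)$, and
$\PP_z=\{h\circ\varphi_t:h\in\PP_{\varphi_tz}\}$ for all $t$;
\item near each point of $M$ there is a basis $h^z_1,\dots,h^z_d$ of $\PP_z$ such that
$(z,w)\mapsto h_i^z(w)$ is continuous on $\{d^u(z,w)\le\rho\}$ for every $\rho$.
\end{enumerate}
\end{definition}

We write $\osc_Ah=\sup_Ah-\inf_Ah$. The next lemma is the unique continuation property.

\begin{lem}\label{remez}
Let $\PP$ be a system and $\rho,\rho_0>0$. There are $C>0$ and a function $\epsilon(\cdot)$
tending to $0$ at $0$ such that, for all $z$ and all $h\in\PP_z$:
\begin{enumerate}
\item if $\varphi_{-s}w\in B(z,\rho)$, then
$\osc_{B(z,\rho)}h\le Ce^{C|s|}\osc_{\varphi_{-s}B(w,\rho_0)}h$;
\item if $A\subset B(z,\rho)$, then $\osc_Ah\le\epsilon(\diam A)\osc_{B(z,\rho)}h$.
\end{enumerate}
\end{lem}

\begin{proof}
Linearly independent functions are already independent on some finite set. By
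continuity and compactness of $M$, there is therefore $\rho_*$ such that the restriction
of $\PP_z$ to $B(z,\rho_*)$ is injective for every $z$. For any $\rho'>0$ and $t$ large,
$\varphi_tB(z,\rho')$ contains $B(\varphi_tz,\rho_*)$. By invariance, the restriction to
$B(z,\rho')$ is injective as well.

So the oscillation on $B(z,\rho')$ is a norm on $\PP_z/\R$, for each $\rho'$. By
continuity and compactness again, any two of these norms are equivalent uniformly in
$z$, and their unit balls are uniformly equicontinuous on $B(z,\rho)$. This gives (2).

Put $N_z(h)=\osc_{B(z,\rho_0)}h$. The equivalence of norms gives
$N_z(h)\le CN_{\varphi_sz}(h\circ\varphi_{-s})$ for $|s|\le1$, hence the same inequality
with constant $Ce^{C|s|}$ for all $s$. If $w'=\varphi_{-s}w\in B(z,\rho)$, then
$h\in\PP_{w'}$, and $\osc_{B(z,\rho)}h\le\osc_{B(w',2\rho)}h\le CN_{w'}(h)$. This
gives (1).
\end{proof}

The following estimate is proved in Sections~\ref{sec:normal} and~\ref{sec:approx}.

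\begin{thm}\label{approx}
Assume that the flow is blockwise bunched. For every $a>0$ there is a system $\PP$ with
the following property. For each $\rho$ there are $C,t_0$ such that, whenever $t\ge t_0$
and $d^s(\varphi_{-t}z,\varphi_{-t}z')\le\delta$, some $h\in\PP_z$ satisfies
\[
|\Theta_{z,z'}-h|\le Ce^{-at}\quad\text{on }B(z,\rho).
\]
\end{thm}

\subsection{Regularity of the roof function}

In this paragraph the flow is as in Theorem~\ref{main}, and we admit
Theorem~\ref{approx}.

\begin{lem}\label{steps}
For every $a>0$ there are $C>0$ and a sequence $\epsilon_m\to0$ such that, for all words
$u,v$ and all letters $i$,
\begin{align}
\omega(ui)&\ge C^{-1}\omega(u)-Ce^{-a|u|},\label{R1}\\
\omega(uv)&\le\epsilon_{|v|}\,\omega(u)+Ce^{-a|u|},\label{R2}\\
\omega(vu)&\le\epsilon_{|v|}\,\omega(u)+Ce^{-a|u|}.\label{R3}
\end{align}
\end{lem}

\begin{proof}
We may assume that $u=u_0\cdots u_n$ is long. Fix pasts $p,p'$ and $x\in[u]$, and let
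$z,z'$ be as in \eqref{dictionary}. Put $\zeta=\sigma^n(p,x)$ and $t=r_n(p,x)\ge cn$, so
that $\varphi_tz=\pi\zeta$. For $x'\in[u]$,
\[
\Delta(p,p';x,x')=\Theta_{\varphi_tz,\varphi_tz'}(\kappa_\zeta(\sigma^nx')).
\]
By Theorem~\ref{approx}, applied with a large enough exponent, the right side differs by
at most $Ce^{-a|u|}$ from $h(\kappa_\zeta(\sigma^nx'))$, for some $h\in\PP_{\pi\zeta}$. By
Lemmas~\ref{cylinders} and~\ref{remez}, the oscillations of $h$ on $B(\pi\zeta,\rho_1)$,
on $\kappa_\zeta[u_n]$ and on $\kappa_\zeta[u_ni]$ are comparable, while its oscillation
on $\kappa_\zeta[u_nv]$ is at most $\epsilon_{|v|}$ times the one on $\kappa_\zeta[u_n]$.
Taking suprema over $p,p'$ gives \eqref{R1} and \eqref{R2}.

The reversed flow is blockwise bunched, and is coded by the reversed sequences. The
quantity $\omega$ is unchanged under this reversal, so \eqref{R3} is \eqref{R2} for the
reversed flow.
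\end{proof}

To absorb the error terms we need a lower bound, valid for all words.

\begin{lem}\label{lower}
There is $a_1>0$ such that $\omega(u)\ge e^{-a_1|u|}$ for every word $u$.
\end{lem}

\begin{proof}
Since the flow is not jointly integrable, there are $z,z'$ and $\delta'$, with
$d^s(z,z')\le\delta'$ and $\delta'$ much smaller than $\delta$, such that $\Theta_{z,z'}$
is not constant on $B(z,\delta')$. For some $a_0$ and all large $t$, this ball is covered
by at most $e^{a_0t}$ sets $\varphi_{-t}B(\varphi_tw,1)$ with $w\in B(z,\delta')$. The
image of the ball under $\Theta_{z,z'}$ is a nontrivial interval. Hence on one of these
sets the oscillation of $\Theta_{z,z'}$ is at least $ce^{-a_0t}$.

Let $w$ correspond to this set, and let $w'$ be the point where the local stable leaf of
$w$ meets the local weak unstable leaf of $z'$. Then $\Theta_{w,w'}-\Theta_{z,z'}$ is
constant. With $z_t=\varphi_tw$ and $z'_t=\varphi_tw'$, the function
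$\Theta_t=\Theta_{z_t,z_t'}$ has oscillation at least $ce^{-a_0t}$ on $B(z_t,1)$. Apply
Theorem~\ref{approx} with $a=a_0+1$. For large $t$ we get $h_t\in\PP_{z_t}$ with
\begin{equation}\label{ht}
|\Theta_t-h_t|\le Ce^{-(a_0+1)t}\ \text{ on }B(z_t,2),\qquad
\osc_{B(z_t,2)}h_t\ge ce^{-a_0t}.
\end{equation}

For each letter $i$ fix a disc $O_i$ whose closure lies in the interior of $R_i$. Fix
$s_0$ so large that, for $s\ge s_0$, an unstable ball of radius $\rho_1$ centered in
$\varphi_sB(z_t,1)$ lies in $\varphi_sB(z_t,2)$. The forward orbit of any unstable ball is
dense, by transitivity. By compactness there is $s_1$, independent of $t$ and $i$, such
that $\varphi_sB(z_t,1)$ meets $O_i$ at some point $\pi(p,x)$, with $x_0=i$, for some
$s\in[s_0,s_1]$.

Now $d^s(z_t,z_t')\to0$. So, for large $t$, the weak unstable leaf of $z'_t$ crosses $R_i$
at a nearby point of the same stable slice, of the form $\pi(p',x)$. By
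\eqref{dictionary}, the functions $x'\mapsto\Delta(p,p';x,x')$ and
$\Theta_t\circ\varphi_{-s}\circ\kappa_{(p,x)}$ differ by a constant. If $u$ begins with
$i$, then \eqref{ht}, Lemma~\ref{cylinders} and Lemma~\ref{remez}(1) yield
\[
\omega(u)\ge e^{-C|u|}e^{-a_0t}-Ce^{-(a_0+1)t}.
\]
It remains to take $t=L|u|$, where $L$ is a large constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorems \ref{abstract} and
\ref{approx}]
We check that $r$ is regular. Use Lemma~\ref{steps} with $a=a_1+1$. By Lemma~\ref{lower},
the error terms are at most $Ce^{-|u|}\omega(u)$. Hence condition (1) of
Definition~\ref{regular} holds for long words $u$, and so does condition (2) for any given
$\epsilon$. For the finitely many remaining words $u$, (1) holds because $\omega>0$, and
(2) holds because $\omega(uv)$ and $\omega(vu)$ are at most $Ce^{-c|v|}$.
\end{proof}

\section{A normal form}\label{sec:normal}

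Fix an integer $K\ge1$. We put the flow in polynomial form up to order $K$ transversally
to the unstable leaves, and deduce a polynomial law for the $K$-jets of the stable leaves.

\subsection{Charts}

Let $f=\varphi_T$, with $T$ so large that $A=Df^{-1}$ satisfies, at every point and for
every block $E$,
\begin{equation}\label{onestep}
\begin{gathered}
\norm{A|E^u_{i+1}}<m(A|E^u_i),\qquad \norm{A|E^s_j}<m(A|E^s_{j+1}),\\
\norm{A|E}\,\norm{(A|E)^{-1}}\,\norm{A|E^u}<1 .
\end{gathered}
\end{equation}
Choose smooth charts $\iota_z(x,y,t)$, defined near $0$ in $E^u(z)\times E^s(z)\times\R$,
centered at $z$ and tangent to the identity, such that
\[
\iota_z(x,0,0)\in W^u(z),\qquad \iota_z(x,y,t)=\varphi_t\iota_z(x,y,0).
\]
They can be taken continuous in $z$ for the $C^\infty$ topology, since the local unstable
leaves are \cite{HPS}. In the charts at $z$ and $f^{-1}z$, the map $f^{-1}$ has the form
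\begin{equation}\label{form}
(x,y,t)\mapsto(F^u(x,y),F^s(x,y),t+F^0(x,y)),\qquad F^s(x,0)=0,\quad F^0(x,0)=0,
\end{equation}
and its linear part is the block diagonal map $A$. We will only change charts by maps of
the form \eqref{form}. Monomials of degree greater than $K$ in $y$ will be ignored. This is
compatible with composition, because $F^s(x,0)=0$.

Write $x=(x^1,\dots,x^k)$ and $y=(y^1,\dots,y^l)$ according to the blocks. Choose an integer
$q\ge2$ such that $\norm{A|E^u}^q\max(\norm A,\norm{A^{-1}})^{K+1}<1$ everywhere. Give
\emph{weights} to the coordinates:
\[
x^i\text{ has weight }q^{i-1},\qquad y^j\text{ has weight }-(l+j)q^k,\qquad
t\text{ has weight }0 .
\]
A monomial in $(x,y)$, occurring in some component of \eqref{form}, is \emph{allowed} if its
weight is at most the weight of that component. There are finitely many allowed monomials
of degree at most $K$ in $y$.

\begin{lem}\label{normal}
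There is a continuous family of polynomial maps $P_z$ of the form \eqref{form}, containing
only allowed monomials, with the following property. For every large $n$ there is a
continuous family of charts $\iota^n_z$ in which the Taylor polynomial of degree $n$ of
$f^{-1}$ is $P_z$, up to monomials of degree greater than $K$ in $y$. For $n'>n$, the charts
$\iota_z^n$ and $\iota_z^{n'}$ agree to order $n$ at $0$.
\end{lem}

\begin{proof}
We remove the monomials which are not allowed, one degree at a time. Conjugating by
$\mathrm{id}+h_z$, with $h_z$ homogeneous of degree $n\ge2$, does not affect lower degrees
and adds $h_{f^{-1}z}\circ A-A\circ h_z$ to the part of degree $n$. To remove the part $G_z$
that is not allowed, we must solve
\[
h_z=A^{-1}\circ(G_z+h_{f^{-1}z}\circ A).
\]
The operator $h\mapsto A^{-1}\circ h\circ A$ preserves the \emph{type} of a monomial, that
is, the block of its component and its degree in each block of variables. It suffices to
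show that this operator contracts each type that is not allowed; the equation then has a
continuous solution. For the norm of multilinear maps, the operator is bounded by the norm
of $A^{-1}$ on the block of the component, times the product of the norms of $A$ on the
blocks of the variables.

Types of degree at least $q$ in $x$ are contracted, by the choice of $q$. Suppose that the
degree in $x$ is less than $q$, so that the $x$ variables contribute at most $q^k$ to the
weight. The following types are then allowed:
\begin{itemize}
\item in a component $x^i$ or $t$, those containing some $y$;
\item in a component $x^i$, those involving only $x^1,\dots,x^{i-1}$;
\item in a component $y^j$, those of degree at least $2$ in $y$, and those containing some
$y^{j'}$ with $j'>j$.
\end{itemize}
Two cases remain. The first is a monomial in $x$ alone, in the component $x^i$, containing
some $x^{i'}$ with $i'\ge i$. The second is the product of some $y^{j'}$, $j'\le j$, and a
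nonconstant monomial in $x$, in the component $y^j$. In both cases, if $E$ is the block of
the component, the first line of \eqref{onestep} bounds the operator by
$\norm{(A|E)^{-1}}\norm{A|E}\norm{A|E^u}$. This is less than $1$.

As the allowed monomials have bounded degree, the resulting polynomial does not depend on
$n$ when $n$ is large.
\end{proof}

\subsection{Jets of stable leaves}

A submanifold of dimension $\dim E^s$ through $(x,0,0)$, transverse to $\{y=0\}$, is locally
a graph $y\mapsto(x+X(y),y,S(y))$ with $X(0)=0$ and $S(0)=0$. Its $K$-jet is described by
\[
\xi=\bigl(x,(X_\alpha),(S_\alpha)\bigr)\in\R^N,\qquad1\le|\alpha|\le K,
\]
where $X_\alpha$ and $S_\alpha$ are the Taylor coefficients. (We identify the fibers of the
blocks with Euclidean spaces by local continuous frames.) If $y^\alpha$ has weight
$-v(\alpha)$, give $X^i_\alpha$ the weight $q^{i-1}+v(\alpha)$ and $S_\alpha$ the weight
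$v(\alpha)$. All the coordinates of $\xi$ now have positive weight. Let $\QQ^R$ be the
finite-dimensional space of polynomials in $\xi$ of weight at most $R$.

\begin{lem}\label{jets}
The map $P_z$ acts on $K$-jets by a polynomial automorphism $\Pi_z$ of $\R^N$, depending
continuously on $z$. For each $R$, the map $Q\mapsto Q\circ\Pi_z$ is an automorphism of
$\QQ^R$.
\end{lem}

\begin{proof}
Consider polynomials in $(\xi,y)$, modulo the monomials of degree greater than $K$ in $y$.
Those of weight at most $R$ form a finite-dimensional space. The components $x^i+X^i(y)$ and
$S(y)$ have weight at most that of $x^i$ and $t$ respectively. Since $P_z$ has only allowed
monomials, the components of
\[
(x',y',t')=P_z(x+X(y),y,S(y))
\]
have weights at most those of the corresponding coordinates.

We have $y'=L(x)y+O(|y|^2)$, where $L(x)$ is block triangular, with constant invertible
diagonal blocks. So the substitution $y\mapsto y'$ is injective and does not increase
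weights. It is therefore bijective on the polynomials of weight at most $R$, for every
$R\in\Z$. Thus $x'$ and $t'$ can be expanded in powers of $y'$ without increasing weights.
The coefficients of these expansions are the components of $\Pi_z(\xi)$, and each has weight
at most that of the corresponding coordinate of $\xi$.

Hence $Q\mapsto Q\circ\Pi_z$ preserves $\QQ^R$. It is injective, because $\Pi_z$ is induced
near $0$ by a local diffeomorphism, so it is bijective. Applying its inverse to the
coordinate functions gives a polynomial inverse of $\Pi_z$.
\end{proof}

For $w\in W^u(z)$ near $z$, let $\xi^n_z(w)$ be the $K$-jet of $W^s(w)$ at $w$, read in the
chart $\iota_z^n$. These vectors are uniformly bounded. By Lemma~\ref{normal} and the
invariance of the stable foliation,
\begin{equation}\label{almost}
\xi^n_{f^{-1}z}(f^{-1}w)=\Pi_z(\xi^n_z(w))+O(d^u(z,w)^{n-K}).
\end{equation}

\begin{prop}\label{exact}
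There are maps $\xi_z:W^u(z)\to\R^N$ such that $(z,w)\mapsto\xi_z(w)$ is continuous on
$\{d^u(z,w)\le\rho\}$ for every $\rho$, such that
$\xi_{f^{-1}z}\circ f^{-1}=\Pi_z\circ\xi_z$, and such that, for every large $n$,
\begin{equation}\label{tangent}
\xi_z(w)=\xi^n_z(w)+O(d^u(z,w)^{n-K})\quad\text{for $w$ near $z$.}
\end{equation}
\end{prop}

\begin{proof}
Let $\Lambda_m=(\Pi_{f^{-m+1}z}\circ\dots\circ\Pi_z)^{-1}$. By Lemma~\ref{jets}, this is a
polynomial map of bounded degree whose coefficients are $O(e^{C_0m})$, with $C_0$ independent
of $n$. By \eqref{almost}, two consecutive terms of the sequence
$\Lambda_m(\xi^n_{f^{-m}z}(f^{-m}w))$ differ by
\[
O\bigl(e^{C_0m}d^u(f^{-m}z,f^{-m}w)^{n-K}\bigr).
\]
For large $n$ this is summable, so the sequence converges, locally uniformly in $(z,w)$. The
limit $\xi_z(w)$ is equivariant and satisfies \eqref{tangent}. It does not depend on $n$,
since $\xi_z^n-\xi_z^{n'}=O(d^u(z,\cdot)^{n-K})$ for $n'>n$.
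\end{proof}

\section{Proof of the approximation estimate}\label{sec:approx}

With $K$ still fixed, set
\[
\PP^R_z=\{Q\circ\xi_z:Q\in\QQ^R\}.
\]
These spaces of functions on $W^u(z)$ are finite-dimensional and $f$-invariant, by
Lemma~\ref{jets} and Proposition~\ref{exact}. They depend a priori on the base point $z$ in
the leaf, and their dimension could jump. We first show that they have the required
approximation property, and then enlarge them to a system.

Let $\JJ$ be the manifold of $K$-jets of submanifolds of $M$ of dimension $\dim E^s$, and let
$\jmath(w)\in\JJ$ be the jet of $W^s(w)$ at $w$. The flow acts smoothly on $\JJ$, and $\jmath$
is equivariant. The local stable leaves are uniformly $C^\infty$ and depend H\"older
continuously on the base point in the $C^0$ sense \cite{HPS}. By interpolation, $\jmath$ is
H\"older.

Below, $G$ denotes a smooth function on a ball of fixed radius in $\JJ$, centered at
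$\jmath(f^{-m}z)$, and its norms are taken on this ball.

\begin{lem}\label{taylor}
For every $a>0$ there are integers $\ell$ and $R$ with the following property. For each $\rho$
there is $C$ such that, for all $z$, all large $m$ and all $G$, some $h\in\PP^R_z$ satisfies
\[
|G\circ\jmath\circ f^{-m}-h|\le C\norm{G}_{C^\ell}e^{-am}\quad\text{on }B(z,\rho).
\]
\end{lem}

\begin{proof}
Put $z_m=f^{-m}z$. The set $f^{-m}B(z,\rho)$ lies in $B(z_m,Ce^{-cm})$. Since $\jmath$ is
H\"older, on this ball $\xi^n_{z_m}$ stays within $Ce^{-c'm}$ of its value at $z_m$, with
$c'>0$ independent of $n$. Choose $\ell$ with $c'\ell>a$, and expand $G$ in the coordinates
$\xi$ about this value. We get a polynomial $Q$ of degree less than $\ell$, with coefficients
$O(\norm G_{C^\ell})$, such that
\[
G\circ\jmath=Q\circ\xi^n_{z_m}+O(\norm G_{C^\ell}e^{-am})
\]
on the ball. If $n$ is large, \eqref{tangent} allows us to replace $\xi^n_{z_m}$ by
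$\xi_{z_m}$. We have $Q\in\QQ^R$ for some $R$ depending only on $\ell$. Take
$h=Q\circ\xi_{z_m}\circ f^{-m}$.
\end{proof}

\begin{lem}\label{saturate}
For every $R$ there is a system $\PP$ with $\PP^R_z\subset\PP_z$ for all $z$.
\end{lem}

\begin{proof}
Let $\PP_z$ be the span of all the functions
\begin{equation}\label{generators}
h=Q\circ\xi_{z'}\circ\varphi_s,\qquad Q\in\QQ^R,\quad s\in\R,\quad z'\in W^u(\varphi_sz).
\end{equation}
Condition (1) of Definition~\ref{system} is clear.

\emph{The dimension of $\PP_z$ is bounded.} By $f$-invariance we may take $0\le s\le T$ in
\eqref{generators}. By Lemma~\ref{jets},
\[
h=Q_m\circ\xi_{f^{-m}z'}\circ\varphi_s\circ f^{-m},
\]
where $Q_m\in\QQ^R$ has coefficients $O(e^{C_Rm})$ and $C_R$ depends only on $R$. Fix $\rho$.
The set $\varphi_sf^{-m}B(z,\rho)$ is exponentially close to $f^{-m}z'$. By \eqref{tangent},
with $n$ large, replacing $\xi_{f^{-m}z'}$ by $\xi^n_{f^{-m}z'}$ causes an error on $B(z,\rho)$
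which tends to $0$ as $m\to\infty$. Now $\xi^n_{f^{-m}z'}\circ\varphi_s$ is a smooth function
of $\jmath$, with derivatives bounded uniformly in $m$. Hence
\[
h=G_m\circ\jmath\circ f^{-m}+o(1)\quad\text{on }B(z,\rho),
\]
where $\norm{G_m}_{C^\ell}=O(e^{C_Rm})$ for every $\ell$. Apply Lemma~\ref{taylor} with
$a=C_R+1$, and let $R'$ be the weight it provides. We find that, on every ball, $h$ is a
uniform limit of elements of the finite-dimensional space $\PP_z^{R'}$. So $h\in\PP_z^{R'}$,
and $\dim\PP_z\le\dim\QQ^{R'}$.

\emph{The dimension is constant.} Choose a basis of $\PP_{z_0}$ made of functions of the form
\eqref{generators}. For $z$ near $z_0$, keep $Q$ and $s$, and move $z'\in W^u(\varphi_sz)$
continuously with $z$. This gives elements of $\PP_z$ which depend continuously on $z$, and
which remain independent near $z_0$. Thus the set where $\dim\PP_z$ is maximal is open. It is
a union of weak unstable leaves, by condition (1). Every weak unstable leaf is dense, so this
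set is all of $M$. The continuous families just constructed are then bases, and condition (2)
holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Let $m=\lfloor t/2T\rfloor$, $z_m=f^{-m}z$ and $z'_m=f^{-m}z'$. Both $z'_m$ and
$f^{-m}B(z,\rho)$ lie within $\eta=Ce^{-ct}$ of $z_m$, where $c>0$ depends only on the flow.
Choose $K$ with $c(K+1)>a$.

The local weak unstable leaf $\mathcal D$ of $z'_m$ carries a smooth time function, equal to $s$
on $\varphi_sW^u_{\mathrm{loc}}(z'_m)$. Given a jet near $\jmath(z_m)$, represent it in the chart
$\iota_{z_m}$ by the graph of a polynomial of degree $K$ in $y$. Intersect this graph with
$\mathcal D$, and let $G$ be the value of the time function at the intersection point. By
transversality and the implicit function theorem, $G$ is smooth, with derivatives of each order
bounded independently of $z,z',t$.

For $w\in f^{-m}B(z,\rho)$, the number $\Theta_{z_m,z'_m}(w)$ is obtained in the same way from the
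actual leaf $W^s(w)$. The intersection takes place at distance $O(\eta)$ from $w$, where the leaf
and its Taylor polynomial differ by $O(\eta^{K+1})$. Therefore
\[
\Theta_{z,z'}=G\circ\jmath\circ f^{-m}+O(e^{-at})\quad\text{on }B(z,\rho).
\]
We conclude by Lemma~\ref{taylor}, applied with exponent $2Ta$, and Lemma~\ref{saturate}.
\end{proof}

\section{Exponential mixing for regular roof functions}\label{sec:abstract}

We now prove Theorem~\ref{abstract}. The outline is that of \cite{Do} and
\cite[\S\S7--8]{AGY}. The cones of functions used there are replaced by a variance computation.

\subsection{A one-sided roof function}

For each letter $i$ fix a point $(p_i,x^i)\in\Sigma$ whose future begins with $i$. With the
notation \eqref{beta}, put
\[
g(p,x)=\beta^s(p_ix,px)+\beta^u(p_ix^i,p_ix)\quad(i=x_0),\qquad \tau=r+g\circ\sigma-g .
\]
These functions are H\"older.

\begin{lem}\label{gauge}
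The function $\tau$ depends only on the future. If $w=w_0\cdots w_{n-1}$ and $x_0=x'_0=i$, then
\[
\tau_n(wx)-\tau_n(wx')=\Delta(p_{w_0}w,p_i;x,x').
\]
\end{lem}

\begin{proof}
If $\zeta,\zeta'$ have the same future, then $g(\zeta')-g(\zeta)=\beta^s(\zeta,\zeta')$. As
$\beta^s(\zeta,\zeta')=r(\zeta')-r(\zeta)+\beta^s(\sigma\zeta,\sigma\zeta')$, we get
$\tau(\zeta)=\tau(\zeta')$. Next, the purely symbolic identity \eqref{four} gives
\[
g(p,x')-g(p,x)=\beta^u(px,px')+\Delta(p_i,p;x,x').
\]
Apply this to $\zeta=(p_{w_0},wx)$ and $\zeta'=(p_{w_0},wx')$, for which the last term vanishes,
and also to $\sigma^n\zeta$ and $\sigma^n\zeta'$. Since
$\beta^u(\sigma^n\zeta,\sigma^n\zeta')=\beta^u(\zeta,\zeta')+r_n(\zeta)-r_n(\zeta')$, the formula
follows.
\end{proof}

We also write $\mu$ for the projection of the Gibbs measure to $\Sigma^+$. It has a normalized
H\"older potential $\Psi$ \cite{PP}. For $|w|=n$, the weights $J_w(x)=e^{\Psi_n(wx)}$ have sum
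$1$. The operators
\[
\LL_\lambda^nF(x)=\sum_{|w|=n}J_w(x)e^{-\lambda\tau_n(wx)}F(wx),\qquad\lambda\in\mathbb C,
\]
satisfy $\int\LL_0F\dd\mu=\int F\dd\mu$. Choose $\theta<1$ such that $\Psi$ and $\tau$ vary by
$O(\theta^{|u|})$ on each cylinder $[u]$, and let $\norm\cdot_\theta$ be the corresponding
Lipschitz norm. We will use the standard bounds
\begin{equation}\label{gibbs}
\begin{gathered}
J_w(x)\ge c^{|w|},\qquad \mu[uv]\ge c^{|v|}\mu[u],\\
|J_w(x')-J_w(x)|\le C\theta^{|u|}J_w(x)\quad\text{for }x,x'\in[u].
\end{gathered}
\end{equation}
We write $\norm\cdot_2$ for the norm of $L^2(\mu)$.

\subsection{An estimate of Dolgopyat type}

\begin{prop}\label{dolgopyat}
There are $b_0,C>0$ and $\gamma<1$ such that
$\norm{\LL_{ib}^nF}_2\le C\gamma^n\norm F_\theta$ for all real $b$ with $|b|\ge b_0$, all $n$ and
all $F$.
\end{prop}

Fix $b$; no constant below depends on it. If $x\ne x'$ have a nonempty longest common prefix $u$,
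put
\[
D(x,x')=|b|\,\omega(u)+\theta^{|u|},
\]
and define
\[
\Lip F(x)=\sup_{x':\,D(x,x')\le1}\frac{|F(x)-F(x')|}{D(x,x')}.
\]
Clearly $\Lip F\le\norm F_\theta$. By condition (2) of Definition~\ref{regular}, there is a
sequence $\epsilon_n\le1$ tending to $0$ such that
\begin{equation}\label{contract}
D(wx,wx')\le\epsilon_nD(x,x')\quad\text{for }|w|=n .
\end{equation}

\begin{lem}\label{LY}
For all $n$, we have $\norm{\Lip(\LL^n_{ib}F)}_2\le C\norm F_2+C\epsilon_n\norm{\Lip F}_2$.
\end{lem}

\begin{proof}
Let $D(x,x')\le1$. By Lemma~\ref{gauge} and \eqref{gibbs}, the values of
$J_we^{-ib\tau_n(w\cdot)}$ at $x$ and $x'$ differ by at most $CJ_w(x)D(x,x')$. Together with
\eqref{contract}, this gives
\[
\Lip(\LL^n_{ib}F)\le C\LL_0^n|F|+C\epsilon_n\LL_0^n(\Lip F).
\]
Finally, $\LL_0$ does not increase the $L^2$ norm.
\end{proof}

\begin{lem}\label{gain}
There are $b_0$, $m$ and $\gamma_0<1$ such that, for $|b|\ge b_0$ and all $n\ge m$,
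\[
\norm{\LL^n_{ib}F}_2^2\le\gamma_0\bigl(\norm F_2^2+\epsilon_n^2\norm{\Lip F}_2^2\bigr).
\]
\end{lem}

\begin{proof}
Let $\UU$ be the set of words $u$ with $|b|\omega(u)\le1/2$, none of whose proper prefixes has
this property. Their cylinders form a finite partition of $\Sigma^+$. If $b_0$ is large, all these
words are long, since $\omega>0$. So $D\le1$ on each $[u]$, $u\in\UU$. By condition (1) of
Definition~\ref{regular},
\begin{equation}\label{level}
c\le|b|\,\omega(u)\le1/2\quad\text{for }u\in\UU .
\end{equation}

Write $H=\LL^n_{ib}F$ and $H_w(x)=e^{-ib\tau_n(wx)}F(wx)$, so that $H=\sum J_wH_w$. Put
\[
E(x)=\sum_{|w|=n}J_w(x)\bigl(|H_w(x)-H(x)|^2+\epsilon_n^2\Lip F(wx)^2\bigr).
\]
The first part of this sum is the variance $\LL_0^n|F|^2(x)-|H(x)|^2$. Hence
\begin{equation}\label{variance}
\int E\dd\mu=\norm F_2^2-\norm H_2^2+\epsilon_n^2\norm{\Lip F}_2^2 .
\end{equation}
We will prove that $\norm H_2^2\le C_1\int E\dd\mu$, with $C_1$ independent of $n$. The lemma then
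holds with $\gamma_0=C_1/(C_1+1)$.

Fix $u\in\UU$. For $x,x'\in[u]$ set
\[
\Delta_w=\tau_n(wx)-\tau_n(wx'),\qquad e_w(x,x')=|H(x')-e^{ib\Delta_w}H(x)| .
\]
By \eqref{contract}, $|H_w(x')-e^{ib\Delta_w}H_w(x)|\le\epsilon_n\Lip F(wx)$. The triangle
inequality and \eqref{gibbs} give
\begin{equation}\label{errors}
\sum_wJ_w(x)\,e_w(x,x')^2\le C(E(x)+E(x')).
\end{equation}

Let $m$ be given by condition (2) of Definition~\ref{regular} for $\epsilon=1/8$. Choose pasts and
futures whose temporal distance has modulus at least $\frac78\omega(u)$, the futures being in $[u]$.
Let $w_*,w'_*$ be the last $m$ letters of the two pasts, and let $v,v'$ be the $m$ letters following
$u$ in the two futures. By additivity, changing one of the four sequences while keeping these letters
changes the temporal distance by at most $\omega(u)/8$. Therefore
\[
\tfrac38\omega(u)\le|\Delta(p,p';x,x')|\le\omega(u)
\]
whenever $p$ ends with $w_*$, $p'$ ends with $w'_*$, $x\in[uv]$ and $x'\in[uv']$.

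Take such $x,x'$, and words $w,w'$ of length $n$ ending with $w_*,w'_*$. By Lemma~\ref{gauge},
$\Delta_w-\Delta_{w'}$ is a temporal distance of the above kind. By \eqref{level},
$|e^{ib\Delta_w}-e^{ib\Delta_{w'}}|\ge c$, and so
\[
|H(x)|\le C\bigl(e_w(x,x')+e_{w'}(x,x')\bigr).
\]
The total weight $\sum J_w(x)$ of the words ending with $w_*$ is $J_{w_*}(x)\ge c^m$, whatever $n$
is, and similarly for $w'_*$. Squaring, averaging over $w$ and $w'$, and using \eqref{errors}, we
get $|H(x)|^2\le C(E(x)+E(x'))$.

For any $x''\in[u]$ and any $w$ we have $|H(x'')|\le|H(x)|+e_w(x,x'')$. Using \eqref{errors} once
more,
\[
|H(x'')|^2\le C\bigl(E(x)+E(x')+E(x'')\bigr).
\]
Average over $x\in[uv]$ and $x'\in[uv']$, and integrate over $x''\in[u]$. By \eqref{gibbs}, we obtain
$\int_{[u]}|H|^2\dd\mu\le C_1\int_{[u]}E\dd\mu$. Summing over $\UU$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dolgopyat}]
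Let $N(F)=\norm F_2^2+\eta\norm{\Lip F}_2^2$. By the two lemmas, for $n\ge m$,
\[
N(\LL^n_{ib}F)\le(\gamma_0+C\eta)\norm F_2^2+(1+C\eta)\epsilon_n^2\norm{\Lip F}_2^2 .
\]
Choose first $\eta$ small, then $n$ large. We get $N(\LL^n_{ib}F)\le\gamma_1N(F)$ with $\gamma_1<1$.
Iterate, and use that $N(F)\le C\norm F_\theta^2$ and that $\LL_{ib}$ does not increase the $L^2$
norm.
\end{proof}

\subsection{Proof of Theorem \ref{abstract}}

Let $U,V$ have H\"older norm at most $1$. Through $(\zeta,s)\mapsto(\zeta,s+g(\zeta))$, we view them
as functions on $\Sigma\times\R$ which are invariant under
$(\zeta,s)\mapsto(\sigma\zeta,s-\tau(\zeta))$. Choose a compactly supported H\"older function $\chi$
whose translates under this map add up to $1$. For compactly supported functions $U',V'$ on
$\Sigma\times\R$, define $I(U')=\iint U'\dd s\dd\mu$ and
\[
\rho_{U',V'}(t)=\sum_{n\in\Z}\iint U'(\zeta,s)\,V'(\sigma^n\zeta,s+t-\tau_n(\zeta))\dd s\dd\mu .
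\]
With $\bar\tau=\int\tau\dd\mu>0$, the correlation of $U$ and $V$ is $\bar\tau^{-1}$ times
\begin{equation}\label{target}
\rho_{\chi U,\chi V}(t)-\bar\tau^{-1}I(\chi U)I(\chi V).
\end{equation}

Let $k\ge1$. Approximate $\chi U$ and $\chi V$ uniformly, within $Ce^{-ck}$, by functions $U_k,V_k$
which depend only on $s$ and $\zeta_{-k},\dots,\zeta_k$, are supported in a fixed strip, and have two
derivatives in $s$ bounded by $e^{Ck}$. For given $(\zeta,s,t)$, a bounded number of $n$ contribute to
$\rho$. So \eqref{target} changes by $O(e^{-ck})$. Next set
\[
U'(\zeta,s)=U_k(\sigma^k\zeta,s-\tau_k(\zeta)),
\]
and define $V'$ similarly. This changes neither $\rho$ nor $I$. The new functions depend only on $s$
and on the future, and are supported in $|s|\le Ck$.

For $t>Ck$, only terms with $n\ge0$ contribute to $\rho_{U',V'}(t)$. Let $\rho^+(t)$ be the sum of the
terms with $n\ge0$. For $\operatorname{Re}\lambda>0$,
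\[
\int_\R e^{-\lambda t}\rho^+(t)\dd t=\sum_{n\ge0}c_n(\lambda),\qquad
c_n(\lambda)=\int\LL_\lambda^n(\widehat U_\lambda)\,\widehat V_\lambda\dd\mu,
\]
where $\widehat U_\lambda=\int e^{\lambda s}U'(\cdot,s)\dd s$ and
$\widehat V_\lambda=\int e^{-\lambda s}V'(\cdot,s)\dd s$. Write $\lambda=a+ib$. For $|a|\le1$,
integration by parts gives
\[
\|\widehat U_\lambda\|_\theta\,\|\widehat V_\lambda\|_\infty\le Ce^{Ck}(1+b^2)^{-1}.
\]
We now continue $\sum c_n$ across the imaginary axis.

\emph{Large $|b|$.} The entire function $c_n$ is bounded by $Ce^{Ck+Cn}(1+b^2)^{-1}$ for $|a|\le1$. By
Proposition~\ref{dolgopyat}, it is bounded by $Ce^{Ck}\gamma^n(1+b^2)^{-1}$ for $a=0$ and $|b|\ge b_0$.
Apply the two-constants theorem in the half-discs of radius $1$ centered at $ib$. Seen from $a+ib$, the
circular arc has harmonic measure $O(|a|)$. So there are $a_0>0$ and $\gamma'<1$ such that
\[
|c_n(a+ib)|\le Ce^{Ck}(\gamma')^n(1+b^2)^{-1}\quad\text{for }|a|\le a_0,\ |b|\ge b_0+1 .
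\]

\emph{Bounded $b\neq0$.} By \cite[Theorem 4.5]{PP}, the spectral radius of $\LL_{ib}$ for the norm
$\norm\cdot_\theta$ is less than $1$, unless $e^{-ib\tau}F$ is a constant multiple of $F\circ\sigma$
for some Lipschitz function $F$ of modulus $1$. In that case $|\LL^n_{ijb}F^j|=1$ for all integers $j$
and all $n$, which contradicts Proposition~\ref{dolgopyat} for large $j$. Hence $\sum\LL_\lambda^n$
converges for $\lambda$ near $ib$.

\emph{Near $0$.} The operator $\LL_\lambda$ has a simple eigenvalue $1-\bar\tau\lambda+O(\lambda^2)$,
and the rest of its spectrum lies in a disc of radius less than $1$ \cite{PP}. So $\sum c_n$ extends
meromorphically near $0$, with at most a simple pole at $0$, of residue $\bar\tau^{-1}I(U')I(V')$.

Altogether, for some $a_*>0$ independent of $k$, $U$ and $V$, the Laplace transform of $\rho^+$ extends
meromorphically to a neighborhood of $\{a\ge-a_*\}$, with no pole other than $0$. Away from $0$, it is
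$O(e^{Ck}(1+b^2)^{-1})$ for $|a|\le a_*$. Moving the contour in the inversion formula to $a=-a_*$
gives
\[
\rho^+(t)=\bar\tau^{-1}I(U')I(V')+O(e^{Ck-a_*t}).
\]
Thus \eqref{target} is $O(e^{-ck}+e^{Ck-a_*t})$ for $t>Ck$. Taking $k=\lfloor\epsilon t\rfloor$, with
$\epsilon$ small, proves Theorem~\ref{abstract}, and with it Theorem~\ref{main}. \qed

\end{document}
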